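\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remintro}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ph}{\vec{\Phi}}
\newcommand{\n}{\vec{n}}
\newcommand{\Imm}{\mathrm{Imm}}
\newcommand{\Conf}{\mathscr{C}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\TT}{\mathscr{T}}
\newcommand{\vol}{\mathrm{vol}}
\renewcommand{\Re}{\mathrm{Re}\,}
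\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The Critical Levels of the Willmore Energy of Spheres\\ Are Not Quantized}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Bryant, the energy of a Willmore sphere in $\R^3$ is a multiple of $4\pi$. Branched Willmore spheres have been studied in order to extend this quantization to min-max values, and so to use the Willmore energy as a Morse function with critical levels in $4\pi\N$. We prove that the Morse theory of the Willmore energy is not quantized: the homology of its sublevel sets in the space of immersed spheres in $\R^3$ changes at infinitely many levels outside $4\pi\N$. In particular there are min-max procedures with fixed boundary, carried out inside an open sublevel set, whose width is not a multiple of $4\pi$. We also find symmetric spheres whose Willmore flow is trapped strictly between two consecutive multiples of $4\pi$.
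\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Quantization and Morse theory for the Willmore energy}

Let $\Imm$ be the space of smooth immersions $\Ph:S^2\to\R^3$, with the $C^\infty$ topology. If $H$ is the mean of the principal curvatures and $g$ is the induced metric, the Willmore energy and its sublevel sets are
\[
W(\Ph)=\int_{S^2}H^2\,d\vol_g,\qquad \Imm^a=\{\Ph\in\Imm:\ W(\Ph)<a\}.
\]
The smooth critical points of $W$ are completely known.

\begin{theorem*}[Bryant, \cite{bryant}]
A Willmore sphere in $\R^3$ is round, or is the image under a M\"obius transformation of a complete minimal surface with embedded planar ends. Its energy belongs to $4\pi\N$.
\end{theorem*}

Rivi\`ere \cite{eversion} proposed to study the topology of $\Imm$ by using $W$ as a Morse function. The difficulty is the lack of compactness. His viscosity method expresses the width of a min-max procedure as a sum of energies of \emph{branched} Willmore spheres, minus a multiple of $4\pi$, and Bryant's theorem does not cover these. Lamm and Nguyen \cite{lamm} extended it to spheres with at most three branch points. Michelat and Rivi\`ere \cite{MR} then addressed the branched spheres of variational origin, with the conclusion that widths belong to $4\pi\N$ \cite[Theorem D]{MR}. Further work in this direction includes \cite{MR2,index,martino}.

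What this programme predicts about the energy landscape can be stated without reference to any method.

\begin{definition*}
A real number $c$ is a \emph{regular level} of $W$ if there is $\eps>0$ such that the inclusion $\Imm^a\subset\Imm^b$ is a weak homotopy equivalence whenever $c-\eps<a<b<c+\eps$. Otherwise $c$ is a \emph{critical level}.
\end{definition*}

A critical level need not be the energy of a smooth Willmore sphere. Building on \cite{KS} and \cite{blatt}, M\"ader-Baumdicker and Seidel \cite{MS} determined the connected components of the sublevel sets up to $12\pi$. Two new components appear at $8\pi$, where there is no smooth critical point. The prediction is that all critical levels, including those due to a loss of compactness, are nevertheless multiples of $4\pi$. We show that this is false.

\subsection{Non-quantized levels and widths}

\begin{main}\label{A}
There are constants $C>0$, $\eta\in(0,1)$ and $m_0\geq C/\eta$ with the following property. For every power of two $m\geq m_0$ there is a number $a_m$ with
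\[
4\pi(m+1)<a_m<4\pi(m+1)+\frac Cm
\]
such that
\[
H_*(\Imm^b,\Imm^{a_m};\Z/2)\neq0\qquad\text{whenever}\quad \frac Cm\leq b-4\pi(m+1)\leq\eta .
\]
In particular, $W$ has a critical level $c_m$ with $0<c_m-4\pi(m+1)\leq C/m$.
\end{main}

Since $4\pi$ is a critical level, the critical levels generate a dense subgroup of $\R$. So quantization cannot be restored by replacing $4\pi$ with a smaller quantum. In terms of min-max procedures we obtain the following.

\begin{main}\label{B}
Let $m$ and $b$ be as in Theorem \ref{A}. There are an integer $d\geq0$ and a continuous map $\gamma_0$ from the closed ball $B^d$ to $\Imm^b$ with the following property. If $\Omega$ is the set of maps $B^d\to\Imm^b$ that are homotopic to $\gamma_0$ in $\Imm^b$ relative to $\partial B^d$, then the width
\[
\beta=\inf_{\gamma\in\Omega}\ \max_{t\in B^d}W(\gamma(t))
\]
satisfies
\[
\sup_{t\in\partial B^d}W(\gamma_0(t))<\beta<b\qquad\text{and}\qquad \beta\notin4\pi\N .
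\]
\end{main}

\begin{remintro}
The class $\Omega$ is preserved by every isotopy of $\Imm$ supported in a sufficiently thin energy window around $\beta$. These are the only deformations used by the min-max principle. The quantization of widths stated in \cite[Theorem D]{MR} therefore cannot be a consequence of this principle and of an analysis of the limiting surfaces alone. We stress what is \emph{not} proved here. We do not know whether the width remains non-quantized when homotopies through arbitrarily high energies are allowed. In particular, we do not decide whether the widths of the classes in $\pi_k(\Imm)$ belong to $4\pi\N$.
\end{remintro}

The new levels are first found among symmetric surfaces. Let $G_m\subset O(3)$ be the symmetry group of a regular $m$-gonal prism, generated by one horizontal and $m$ vertical reflections. An immersion is \emph{symmetric} if it commutes with $G_m$.

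\begin{main}\label{C}
For every integer $m\geq m_0$, the space of symmetric immersions with $W<4\pi(m+1)+\eta$ has a path component $\mathscr{V}_m$ such that
\[
4\pi(m+1)<\inf_{\mathscr{V}_m}W<4\pi(m+1)+\frac Cm .
\]
A Willmore flow that starts in $\mathscr{V}_m$ stays there. At the end of its maximal interval of existence, its energy converges to a number that is not a multiple of $4\pi$.
\end{main}

\subsection{A closed chain of branch points}

We start from a branched covering of the unit sphere of degree $m+1$, with $m$ branch points of multiplicity three on the equator. It consists of a main sheet and of $m$ further sheets, each attached along the short arc between two consecutive branch values. We reflect each of these $m$ sheets in the tangent plane at its arc, so that it lies outside the unit sphere, and we replace each branch point by a small Enneper surface. Each reflection costs $O(m^{-2})$ in energy, so the total is $4\pi(m+1)+O(1/m)$.

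For the right choice of Enneper surfaces, the image of the equator is a plane curve of turning number $2m+1$. This forces $W\geq4\pi(m+1)$. Near our surface, equality would require all the sheets to lie on a single round sphere, since they are tied together by the branch points, and this is incompatible with the turning number. In $S^3$ one could push the reflected sheets back through the point at infinity. In $\R^3$ that point is an obstacle, and our results say nothing about immersions into $S^3$.

A symmetric local minimum is not in general a local minimum. To show that it changes the topology of the full sublevel sets, we prove that \emph{finitely many} scalar symmetry conditions already trap the energy above $4\pi(m+1)$. We then conclude by Smith theory, in the strong form given by the generalised Sullivan conjecture. This is the only step in which $m$ must be a power of two.

Several ingredients have precedents. Turning numbers were used for Willmore spheres of revolution in \cite{blatt,MS}. The gluing of Enneper's surface at a branch point of multiplicity three appears in \cite{marque}. Lower bounds for the energy of sphere-valued maps by their degrees over reflection chambers are used in \cite{MRZ}. For Borsuk--Ulam theorems for $p$-groups in variational problems, see \cite{bartsch}.

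\section{Outline of the proofs of the main results}

Section \ref{s3} introduces two functionals on conformal immersions: $\DD$, which measures the distance to the configuration just described, and $\TT$, a normalised turning number. Section \ref{s4} constructs a symmetric immersion $\Ph_m$ with $\DD$ close to $0$ and $\TT$ close to $2$. Section \ref{s5} studies almost symmetric immersions of low energy in the region $\{\DD\leq\delta,\ \TT\geq1\}$. They stay away from the boundary of this region, and their energy stays above $4\pi(m+1)$. This is summed up in Proposition \ref{trap}. The published results we use are stated in the appendix.

\textbf{\ref{A}.} This follows from Proposition \ref{trap} and Theorem \ref{sullivan}.

\textbf{\ref{B}.} This is a formal consequence of Theorem \ref{A}.

\textbf{\ref{C}.} This is Proposition \ref{trap} applied to a path of symmetric immersions.

\section{Gauss maps, symmetries and folding}\label{s3}

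\subsection{The two curvature measures}

We orient the unit sphere $S^2\subset\R^3$ by its outer normal and write $\vol$ for its area measure. Let $U$ be a Riemann surface and $v\in W^{1,2}_{\mathrm{loc}}(U,S^2)$. In a holomorphic coordinate $u=u_1+iu_2$, define the measures
\[
J(v)=v\cdot(\partial_1v\times\partial_2v)\,du_1du_2,\qquad
\mu^\pm(v)=\frac14|\partial_2v\pm v\times\partial_1v|^2\,du_1du_2 .
\]
They do not depend on the coordinate, and
\begin{equation}\label{basic}
\mu^+(v)+\mu^-(v)=\tfrac12|\nabla v|^2du_1du_2,\qquad
\mu^+(v)-\mu^-(v)=J(v),\qquad v_3\,J(v)=dv_1\wedge dv_2 .
\end{equation}
We have $\mu^-(v)=0$ exactly when $v$ is holomorphic.

Let $\Ph$ be a conformal immersion, with metric $e^{2\lambda}|du|^2$, Gauss curvature $K$ and Gauss map $\n=e^{-2\lambda}\partial_1\Ph\times\partial_2\Ph$. Then
\begin{equation}\label{gauss}
\mu^+(\n)=H^2d\vol_g,\qquad \mu^-(\n)=(H^2-K)\,d\vol_g,\qquad -\Delta\lambda\,du_1du_2=J(\n).
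\end{equation}
If the domain is $S^2$, the total masses of $\mu^+(\n)$ and $\mu^-(\n)$ are $W(\Ph)$ and $W(\Ph)-4\pi$. We denote by $\Conf\subset\Imm$ the set of conformal immersions of the round sphere, and we put $\Conf^a=\Conf\cap\Imm^a$.

\subsection{The group and the two functionals}

Fix $m\geq2$. We use the holomorphic coordinates $z$, $u$ and $\zeta$ given by
\[
z=\frac{x_1+ix_2}{1+x_3}=e^{iu/m},\qquad \zeta=z^m=e^{iu}.
\]
The northern hemisphere is $\{|z|<1\}$, that is, $\{\Im u>0\}$ together with the pole. We write $s=\mathrm{sign}(x_3)$. The group $G=G_m$ has order $4m$. It is generated by $z\mapsto e^{2\pi i/m}z$, by $z\mapsto\bar z$, and by the reflection $\sigma(x)=(x_1,x_2,-x_3)$. It acts on $\Imm$ and on $\Conf$ by $g\cdot\Ph=g\circ\Ph\circ g^{-1}$. This action preserves $W$, and the Gauss map of $g\cdot\Ph$ is $g\circ\n\circ g^{-1}$.

Let $A=\{u\in2\pi\Z\}$ and $B=\{u\in\pi+2\pi\Z\}$. These are two orbits of $m$ points on the equator. Apart from them and the two poles, every orbit has at least $2m$ points. For $p\in A\cup B$, with coordinate $u_p$, let $D_p=\{|u-u_p|<1\}$ and $\chi_p=(1-|u-u_p|)_+$. The closures of the discs $D_p$ are disjoint. Put $\chi_A=\sum_{p\in A}\chi_p$ and $\chi_B=\sum_{p\in B}\chi_p$. For $\Ph\in\Conf$ define
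\begin{align*}
\DD(\Ph)&=\int_{S^2}|\n(x)-x|^2d\vol+\frac1m\int_{S^2}(1-\chi_A)\,d\mu^+(\n)+\frac1m\int_{S^2}(1-\chi_B)\,d\mu^-(\n),\\
\TT(\Ph)&=\frac1{2\pi m}\int_{S^2}s\,n_3\,J(\n).
\end{align*}
Both functionals are continuous and $G$-invariant.

For $\Ph\in\Imm$, let $h_{\Ph}$ be the normalised diffeomorphism of Theorem \ref{unif}, so that $\Ph\circ h_{\Ph}\in\Conf$.

\begin{lemma}\label{equivunif}
If $\Ph$ is symmetric, then $h=h_{\Ph}$ commutes with $G$. Hence $\Ph\circ h$ is symmetric.
\end{lemma}

\begin{proof}
The reflections $\sigma$ and $z\mapsto\bar z$ fix $e_1$ and preserve the set of poles, so they commute with $h$ by uniqueness. If $\omega$ is the rotation $z\mapsto e^{2\pi i/m}z$, then $h^{-1}\omega h$ is holomorphic and fixes both poles. Its differential at $z=0$ is conjugate to that of $\omega$ by an orientation-preserving linear map, so $h^{-1}\omega h=\omega$.
\end{proof}

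\subsection{Folding}

Let $v\in W^{1,2}(S^2,S^2)$ commute with $\sigma$. Then $v_3$ has zero trace on the equator. Therefore the \emph{folded map}
\[
\widetilde v=(v_1,v_2,s|v_3|)
\]
belongs to $W^{1,2}(S^2,S^2)$, and $|\nabla\widetilde v|=|\nabla v|$ almost everywhere. Put $\tau(v)=\deg\widetilde v$.

\begin{lemma}\label{fold}
With this notation, the following hold.
\begin{enumerate}
\item[(1)] $\displaystyle\int_{S^2}s\,v_3J(v)=2\pi\tau(v)$ and $\displaystyle\frac12\int_{S^2}|\nabla v|^2=4\pi\tau(v)+2\mu^-(\widetilde v)(S^2)$.
\item[(2)] If $v$ commutes with $G_m$, then $\tau(v)\equiv1\pmod m$.
\item[(3)] If $\mu^-(\widetilde v)=0$ and $v$ is not constant, then $\widetilde v$ is a finite Blaschke product in the coordinate $z$. It has no critical point on the equator, and either $v=\widetilde v$ or $v=\sigma\circ\widetilde v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{basic} we have $|\widetilde v_3|J(\widetilde v)=s\,dv_1\wedge dv_2=s\,v_3J(v)$. As $\int_{S^2}|x_3|\,d\vol=2\pi$, part (1) follows from Theorem \ref{degree} and \eqref{basic}.

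Moreover $2\pi\tau(v)=2\int_{|z|<1}dv_1\wedge dv_2$, so $\tau(v)$ is the degree of the trace of $v_1+iv_2$ on the equator. Under the hypothesis of (2), the mollifications of this trace commute with the rotation of angle $2\pi/m$. Their winding number is therefore congruent to $1$ modulo $m$.

In (3), $\widetilde v$ is a non-constant rational map that preserves each closed hemisphere, hence a finite Blaschke product. Such a product has no critical point on the unit circle. The function $|v_3|$ is smooth and positive in the open northern hemisphere. So $v_3/|v_3|$ is a function of class $W^{1,2}_{\mathrm{loc}}$ there with values in $\{\pm1\}$, and it is constant.
\end{proof}

\section{The model surfaces}\label{s4}

\begin{prop}\label{model}
There is a constant $C$ such that for all large $m$ there is a symmetric $\Ph_m\in\Conf$ with
\[
W(\Ph_m)<4\pi(m+1)+\frac Cm,\qquad \lim_{m\to\infty}\DD(\Ph_m)=0,\qquad\lim_{m\to\infty}\TT(\Ph_m)=2 .
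\]
\end{prop}

\begin{proof}
\textbf{Step 1. A branched covering.} Consider
\[
R(z)=z\,\frac{(m+1)-(m-1)z^m}{(m-1)-(m+1)z^m},\qquad
R'(z)=(m^2-1)\left(\frac{1+z^m}{(m-1)-(m+1)z^m}\right)^2 .
\]
This defines a map $\vec R=(R_1,R_2,R_3):S^2\to S^2\subset\R^3$ of degree $m+1$ that commutes with $G$. Its critical points are the points of $B$. Each of them is fixed and has local degree three. Away from $B$, the map $\vec R$ is a totally umbilic conformal immersion with Gauss map $\vec R$. As $m\to\infty$, it converges to the identity locally uniformly off the equator.

\textbf{Step 2. Reflecting $m$ sheets.} Use the coordinate $\xi=2m(z-1)/(i(z+1))$ in the target. Then
\[
x_1=\frac{1-|\xi/2m|^2}{1+|\xi/2m|^2},\qquad x_2+ix_3=\frac{\xi/m}{1+|\xi/2m|^2}.
\]
We have $R=e^{iu/m}(1+it)/(1-it)$ with $t=\cot(u/2)/m$. The addition formula for the tangent gives
\[
\frac1{\xi\circ R}=\frac{1-m^{-1}\tan(u/2m)\cot(u/2)}{2m\tan(u/2m)+2\cot(u/2)}
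\ \underset{m\to\infty}{\longrightarrow}\ \frac1{u+2\cot(u/2)}=\frac u4+O(u^3),
\]
uniformly near $u=0$. Hence there is $r\in(0,1/2)$, independent of $m$, with the following properties for large $m$.
\begin{enumerate}
\item[(i)] $\vec R$ is injective on $\{|u|\leq2r\}$ and maps the northern half of this disc into the southern hemisphere.
\item[(ii)] For each fixed $r'\leq r$, the image of $\{|u|\leq r'\}$ has area tending to $4\pi$.
\item[(iii)] On the annulus $\{r\leq|u|\leq2r\}$, the maps $m(\vec R-e_1)$ converge smoothly to an immersion, and $1-R_1=O(m^{-2})$ in $C^2$.
\end{enumerate}
Fix a smooth radial function $\psi(u)$, equal to $1$ for $|u|\leq r$ and supported in $\{|u|<2r\}$. Replace $\vec R$ by
\[
\vec R+2\psi\,(1-R_1)\,e_1 ,
\]
and make the corresponding change at the other points of $A$, by rotation. By (iii), the new map is an immersion on the annulus, with dilatation $1+O(1/m)$, and the integral of $H^2-K$ over the annulus is $O(m^{-2})$. On $\{|u|\leq r\}$ it is the reflection of $\vec R$ in the plane $x_1=1$, and its Gauss map is $(R_1,-R_2,-R_3)$. By (i) and (ii),
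\begin{equation}\label{modelA}
\int_{|u|\leq r'}H^2d\vol_g\longrightarrow4\pi,\qquad
\int_{|u|\leq r}s\,n_3K\,d\vol_g\longrightarrow2\pi .
\end{equation}

\textbf{Step 3. Removing the branch points.} In this step $m$ is fixed. Let $q\in B$. Extend the inverse of the stereographic projection from $-q$ to a M\"obius transformation $M$ from $(\C\times\R)\cup\{\infty\}$ to $\R^3\cup\{\infty\}$. We normalise it so that it is holomorphic from $\C\times\{0\}$ to $S^2$, sends $0$ to $q$, and sends the real axis to the equator. The two reflections of $G$ that fix $q$ then correspond to $(y,t)\mapsto(\pm\bar y,t)$. Near $q$ we can write $M^{-1}\circ\vec R=(w^3,0)$, for a holomorphic coordinate $w$ in which these reflections act by $w\mapsto\pm\bar w$.

Let $\psi_0(|w|)$ be a cut-off function, equal to $1$ near $q$ and supported in a small disc contained in $\{|u-u_q|<1/m\}$. For small real $\eps\neq0$, replace $\vec R$ on this disc by $M\circ\vec E_\eps$, where
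\[
\vec E_\eps(w)=\left(w^3-3\eps^2\psi_0\,\bar w,\ 3\eps\psi_0\,\Re(w^2)\right).
\]
This map commutes with both reflections. Away from $w=0$ it converges smoothly to $(w^3,0)$ as $\eps\to0$. Where $\psi_0=1$ we have
\[
\vec E_\eps(|\eps|w)=|\eps|^3\left(w^3-3\bar w,\ \pm3\Re(w^2)\right),
\]
with the sign of $\eps$. This is a conformal parametrisation of Enneper's minimal surface, whose Gauss map is an anti-holomorphic bijection from $\C\cup\{\infty\}$ to $S^2$.

After rescaling, $M\circ\vec E_\eps$ converges smoothly on compact sets to the image of this surface under $dM(0)$. The Gauss map of the limit commutes with $\sigma$, so it sends the northern half-plane onto one of the two hemispheres. Changing the sign of $\eps$ exchanges the two possibilities. We choose the sign for which the image is the southern hemisphere, so that the integral of $s\,n_3K$ over the limit surface is $2\pi$.

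The measure $(H^2-K)\,d\vol_g$ is M\"obius invariant. We may therefore take $|\eps|$ so small that, on the modified disc, the new map is an immersion with dilatation at most $1+1/m$ and $\int(H^2-K)\,d\vol_g\leq4\pi+m^{-2}$. We may also arrange that on a smaller disc $D'_q$,
\begin{equation}\label{modelB}
\int_{D_q'}(H^2-K)\,d\vol_g\geq4\pi-\frac1m,\qquad
\left|\int_{D'_q}s\,n_3K\,d\vol_g-2\pi\right|\leq\frac1m .
\end{equation}
We make the corresponding change at the other points of $B$, by rotation.

\textbf{Step 4. Conclusion.} We have obtained a symmetric immersion $\vec\Psi_m$ with
\[
W(\vec\Psi_m)=4\pi+\int_{S^2}(H^2-K)\,d\vol_g\leq4\pi+m\left(4\pi+O(m^{-2})\right).
\]
By \eqref{modelA} and \eqref{modelB}, the discs appearing there carry all but $o(m)$ of each of the measures $H^2d\vol_g$ and $(H^2-K)\,d\vol_g$. As $|K|\leq H^2+(H^2-K)$, it follows that $\int_{S^2}s\,n_3K\,d\vol_g=4\pi m+o(m)$.

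Put $h_m=h_{\vec\Psi_m}$ and $\Ph_m=\vec\Psi_m\circ h_m$. By Lemma \ref{equivunif}, $\Ph_m$ is symmetric and $h_m$ preserves $s$, so $\TT(\Ph_m)\to2$. The dilatation of $h_m$ tends to $1$, so $h_m$ converges uniformly to the identity. Its lift to the $u$-plane fixes $0$ and $2\pi$, so this lift also converges to the identity, locally uniformly. The first convergence and Step 1 show that the first term of $\DD(\Ph_m)$ tends to $0$. The second, with \eqref{modelA} and \eqref{modelB}, shows that $\int\chi_p\,d\mu^+(\n)\to4\pi$ for $p\in A$ and $\int\chi_q\,d\mu^-(\n)\to4\pi$ for $q\in B$. Since $W(\Ph_m)/m\leq4\pi+o(1)$, the other two terms of $\DD(\Ph_m)$ tend to $0$.
\end{proof}

\section{Almost symmetric immersions}\label{s5}

\subsection{Observables and bubbles}

An \emph{observable} is a functional on $\Conf$ of the form
\[
L(\Ph)=\int_{S^2}\varphi\big(x,\n(x),s(x)\big)\,d\nu(x),
\]
where $\varphi$ is continuous on $S^2\times S^2\times\{\pm1\}$ and $\nu$ is one of $\vol$, $\mu^+(\n)$, $\mu^-(\n)$. Observables are continuous, and $W$, $\DD$, $\TT$ are sums of observables.

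\begin{defi}\label{defseq}
A sequence $\{\Ph_k\}\subset\Conf$ is a \emph{$\delta$-sequence of order $m$} if:
\begin{enumerate}
\item[(a)] $\DD(\Ph_k)\leq\delta$, $\TT(\Ph_k)\geq1$ and $W(\Ph_k)\leq4\pi(m+1)+1$ for all $k$;
\item[(b)] $L(g\cdot\Ph_k)-L(\Ph_k)\to0$ for every observable $L$ and every $g\in G_m$;
\item[(c)] all observables converge, and the Gauss maps $\n_k$ converge weakly in $W^{1,2}$.
\end{enumerate}
We write $\n_\infty$, $\mu^\pm_\infty$, $W_\infty$, $\DD_\infty$, $\TT_\infty$ for the limits of $\n_k$, $\mu^\pm(\n_k)$, $W(\Ph_k)$, $\DD(\Ph_k)$, $\TT(\Ph_k)$.
\end{defi}

A sequence satisfying (a) and (b) has a subsequence satisfying (c). By (b), the map $\n_\infty$ commutes with $G$ and the measures $\mu^\pm_\infty$ are $G$-invariant. The numbers
\[
t_p=\lim_{k\to\infty}\int\chi_p\,s\,n_{k,3}\,J(\n_k),\qquad p\in A\cup B,
\]
depend only on the orbit of $p$. From (a) and the invariance we get, for $p\in A$ and $q\in B$,
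\begin{equation}\label{small}
\mu^-_\infty(\overline{D_p})+\int_{\overline{D_p}}(1-\chi_p)\,d\mu^+_\infty\leq\delta,\qquad
\mu^+_\infty(\overline{D_q})+\int_{\overline{D_q}}(1-\chi_q)\,d\mu^-_\infty\leq\delta,
\end{equation}
\begin{equation}\label{rest}
\int(1-\chi_A-\chi_B)\,d(\mu^+_\infty+\mu^-_\infty)\leq\delta m,\qquad |2\pi\TT_\infty-t_p-t_q|\leq\delta .
\end{equation}

The bubbles that form along the sequence may be arbitrarily small. The dependence of observables on $s$ is what allows condition (b) to fix their orientation.

\begin{lemma}\label{bubble}
Let $\eps>0$. If $\delta$ is small enough and $m$ is large enough, every $\delta$-sequence of order $m$ satisfies, for $p\in A$ and $q\in B$,
\[
\left|\int\chi_p\,d\mu_\infty^+-4\pi\right|+\left|\int\chi_q\,d\mu_\infty^--4\pi\right|+|t_p-2\pi|+|t_q-2\pi|\leq\eps .
\]
\end{lemma}

\begin{proof}
Suppose that for each $j$ we are given a $\delta_j$-sequence of order $m_j$, where $\delta_j\to0$ and $m_j\to\infty$. It suffices to show that the left-hand side tends to $0$ along a subsequence. We take $u_p=0$ and $u_q=\pi$.

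The inequality $\TT\geq1$ gives $2W-4\pi\geq2\pi m$. So we may assume that $W_\infty/m_j\to a\in[\pi,4\pi]$. By (a), both $\int\chi_p\,d\mu^+_\infty$ and $\int\chi_q\,d\mu^-_\infty$ then tend to $a$. For $f\in\{1,y_1,y_2\}$, the observable $\int\chi_p\,s\,f(\n)\,d\mu^+(\n)$ changes sign under $\sigma$, so it tends to $0$ along each sequence.

Let $v_j$ be the restriction to $\overline{D_p}=\{|u|\leq1\}$ of the Gauss map of a sufficiently late term of the $j$-th sequence. By \eqref{small}, we can arrange that as $j\to\infty$,
\begin{equation}\label{vj}
\mu^+(v_j)\rightharpoonup a\,\delta_0,\qquad\mu^-(v_j)\rightharpoonup0,\qquad
\int s\,f(v_j)\,d\mu^+(v_j)\to0\quad(f=1,y_1,y_2),
\end{equation}
and that $\int s\,v_{j,3}\,d\mu^+(v_j)-t_p\to0$. Here $\delta_0$ is the Dirac mass at $u=0$.

Choose $r_j\in(1/2,1)$ with $\int_{|u|=r_j}|\nabla v_j|^2\to0$. The oscillation of $v_j$ on this circle tends to $0$. Outside the circle, replace $v_j$ by the radial projection to $S^2$ of its harmonic extension, whose energy tends to $0$. Now $v_j$ is defined on $\C\cup\{\infty\}$ and the preceding properties still hold. Since $4\pi\deg v_j\to a$, we have $a=4\pi$ and $\deg v_j=1$ for large $j$.

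By Theorem \ref{stability}, there are M\"obius maps $\omega_j:\C\cup\{\infty\}\to S^2$ with $\nabla(v_j\circ\omega_j^{-1}-\mathrm{id})\to0$ in $L^2(S^2)$. Any limit of $v_j\circ\omega_j^{-1}$ is a translate of the identity with values in $S^2$, so $v_j\circ\omega_j^{-1}\to\mathrm{id}$ in $W^{1,2}$. Hence, for every continuous $f$,
\[
\int s\,f(v_j)\,d\mu^+(v_j)=\int_{S^2}(s\circ\omega_j^{-1})\,f\,d\vol+o(1).
\]
The function $s\circ\omega_j^{-1}$ equals $1$ on a spherical cap and $-1$ on its complement. By \eqref{vj} with $f=1$, a subsequence of these caps converges to a hemisphere, with centre $c$ say. Then $\int s\,v_j\,d\mu^+(v_j)\to2\pi c$. By \eqref{vj} with $f=y_1,y_2$, we get $c=\pm e_3$, and so $t_p\to\pm2\pi$.

The same argument applies at $q$ after composing with $u\mapsto\pi-\bar u$, which preserves $s$ and exchanges $\mu^+$ and $\mu^-$. Thus $t_q\to\pm2\pi$. By \eqref{rest} we have $t_p+t_q\geq2\pi-\delta_j$, so both signs are positive.
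\end{proof}

From now on we take $\eps=1/10$ and fix $\delta\leq\eps$ so that Lemma \ref{bubble} holds for all large $m$.

\subsection{Branch points of umbilic limits}

So far we have treated Gauss maps as arbitrary maps to $S^2$. The next lemma uses the fact that they come from immersions.

\begin{lemma}\label{codazzi}
Let $\Ph_k$ be conformal immersions of a disc $U\subset\C$ centred at $0$, with metrics $e^{2\lambda_k}|du|^2$. Assume that $\nabla\lambda_k$ is bounded in $L^{3/2}(U)$, that $\n_k$ converges weakly in $W^{1,2}(U)$ to a holomorphic map $v$, and that
\[
J(\n_k)\rightharpoonup J(v)-4\pi\delta_0\quad\text{in }U.
\]
Then $dv(0)=0$.
\end{lemma}

\begin{proof}
Suppose not, and shrink $U$ so that $dv$ does not vanish. Rescale $\Ph_k$ so that $\lambda_k$ has mean zero. Along a subsequence, $\lambda_k\to\lambda$ in $L^1$ and almost everywhere. By \eqref{gauss}, the function $\lambda-2\log|u|$ is smooth.

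We may assume that the measures $|J(\n_k)|$ converge. Remove from $U$ the origin and the finitely many atoms of mass at least $1$ of their limit. We obtain a connected open set $U'$. Each point of $U'$ is the centre of a disc on which $\|\Delta\lambda_k\|_{L^1}\leq1$ for large $k$. On such a disc, write $\lambda_k$ as the sum of a function vanishing on the boundary and of a harmonic function. Theorem \ref{BM} applies to the first. The second is bounded in $L^1$, hence locally bounded. So $e^{\lambda_k}$ is bounded in $L^6_{\mathrm{loc}}(U')$. Since
\[
|\nabla^2\Ph_k|\leq C'e^{\lambda_k}\left(|\nabla\lambda_k|+|\nabla\n_k|\right),
\]
a subsequence of $\partial_u\Ph_k$ converges weakly in $W^{1,6/5}_{\mathrm{loc}}(U')$, and almost everywhere, to some $\vec e:U'\to\C^3$.

We have $\n_k\times\partial_u\Ph_k=i\,\partial_u\Ph_k$, and $\Delta\Ph_k$ is real and parallel to $\n_k$. As $\n_k\to v$ in every $L^r$ with $r<\infty$, we get $v\times\vec e=i\vec e$, and $\partial_{\bar u}\vec e$ is real and parallel to $v$. Also $\sqrt2\,|\vec e|=e^\lambda$. The solutions of $v\times\vec e=i\vec e$ form a complex line, spanned by $\partial_uv$. So $\vec e=f\,\partial_uv$ with $f\in W^{1,6/5}_{\mathrm{loc}}(U',\C)$, and
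\[
\partial_{\bar u}\vec e=(\partial_{\bar u}f)\,\partial_uv-\tfrac14f\,|\nabla v|^2\,v .
\]
It follows that $f$ is holomorphic and real, hence constant. Then $e^\lambda$ is a constant multiple of $|\partial_uv|$. This is impossible, because $e^\lambda$ vanishes at $0$ and nowhere else.
\end{proof}

To apply the lemma we need a bound on the conformal factor that is uniform in $m$.

\begin{lemma}\label{factor}
There is a universal constant $C_0$ such that, for every $\delta$-sequence of any order and every $q\in B$, the conformal factors $\lambda_k$ in the coordinate $u$ satisfy
\[
\limsup_{k\to\infty}\|\nabla\lambda_k\|_{L^{3/2}(D_q)}\leq C_0 .
\]
\end{lemma}

\begin{proof}
Write the metric of $\Ph_k$ as $e^{2\alpha_k}$ times the round metric. Then $-\Delta\alpha_k\,d\vol=J(\n_k)-\vol$. The operator $\nabla\Delta^{-1}$ on $S^2$ is compact from measures of total mass zero to $L^{3/2}$. So $\nabla\alpha_k\to\nabla\alpha$ in $L^{3/2}$, where $-\Delta\alpha\,d\vol$ is the $G$-invariant measure $\kappa=\mu^+_\infty-\mu^-_\infty-\vol$.

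Thus $\alpha$ is a function of $\zeta=z^m$. On the $\zeta$-sphere, its Laplacian is $-1/m$ times the push-forward of $\kappa$, and its total variation is at most $2W_\infty/m$. Hence its gradient on the $\zeta$-sphere is bounded in $L^{3/2}$ by a universal constant. Finally, $\zeta=e^{iu}$ is a chart on $D_q$ that does not depend on $m$, and $\lambda_k=\alpha_k-\log(m\cosh(u_2/m))$.
\end{proof}

\subsection{The strict lower bound}

\begin{prop}\label{gap}
If $m$ is large enough, every $\delta$-sequence of order $m$ satisfies $\TT_\infty>1$ and
\[
W_\infty-4\pi(m+1)\geq\mu^-\big(\widetilde{\n_\infty}\big)(S^2)>0 .
\]
\end{prop}

\begin{proof}
The inequality $\TT_\infty>1$ follows from Lemma \ref{bubble} and \eqref{rest}. Put $v=\n_\infty$. By Theorem \ref{concentration},
\begin{equation}\label{decomp}
\mu^\pm_\infty=\mu^\pm(v)+4\pi\sum_pd_p^\pm\,\delta_p+\varrho,
\end{equation}
where the integers $d_p$ are constant on orbits. An orbit of $2m$ or more atoms would have too much mass, so $d_p=0$ except on $A\cup B$ and at the poles. By \eqref{small} and Lemma \ref{bubble}, we have $d_p\in\{0,1\}$ on $A$ and $d_p\in\{0,-1\}$ on $B$, and $\int\chi_p\,d\varrho\leq\delta$ for every $p\in A\cup B$.

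\textbf{Step 1. The turning number.} We claim that for $p\in A\cup B$,
\begin{equation}\label{local}
\left|\int\chi_p\,s\,v_3J(v)+2\pi|d_p|-2\pi\right|\leq3\eps .
\end{equation}
If $|d_p|=1$, then \eqref{decomp}, \eqref{small} and Lemma \ref{bubble} give $\frac12\int\chi_p|\nabla v|^2\leq2\eps$, which proves \eqref{local}. If $d_p=0$, then
\[
\lim_{k\to\infty}\frac12\int\chi_p|\nabla(\n_k-v)|^2=2\int\chi_p\,d\varrho\leq2\eps .
\]
By \eqref{basic} and weak convergence,
\[
t_p-\int\chi_p\,s\,v_3J(v)=\lim_{k\to\infty}\int\chi_p\,s\;d(n_{k,1}-v_1)\wedge d(n_{k,2}-v_2).
\]
This is at most $2\eps$ in absolute value, and \eqref{local} follows from Lemma \ref{bubble}.

Let $\ell=\tau(v)+\sum_{p\in A\cup B}|d_p|$. Summing \eqref{local}, and using \eqref{rest} and Lemma \ref{fold}(1), we find $2\pi|\ell-2m|\leq7\eps m$. By Lemma \ref{fold}(2), $\ell\equiv1\pmod m$. Hence $\ell=2m+1$. Now \eqref{decomp} and Lemma \ref{fold}(1) give
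\[
2W_\infty-4\pi=(\mu_\infty^++\mu_\infty^-)(S^2)\geq4\pi\ell+2\mu^-(\widetilde v)(S^2),
\]
which is the first inequality.

\textbf{Step 2. Strictness.} Suppose that $\mu^-(\widetilde v)=0$. The map $v$ is not constant, since it commutes with $G$. If $v=\sigma\circ\widetilde v$, then $x_3v_3\leq0$, so
\[
\int|v-x|^2d\vol\geq\int x_3^2\,d\vol=\frac{4\pi}3>\delta,
\]
which is excluded. By Lemma \ref{fold}(3), $v$ is therefore holomorphic, with no critical point on the equator.

Let $q\in B$. Since $\mu^-(v)=0$ and $\int\chi_q\,d\varrho\leq\delta$, Lemma \ref{bubble} and \eqref{decomp} force $d_q=-1$. So $J(\n_k)\rightharpoonup J(v)-4\pi\delta_q$ in $D_q$. Lemmas \ref{codazzi} and \ref{factor} give $dv(q)=0$, a contradiction.
\end{proof}

\subsection{A uniform barrier}

The energy of $\Ph_m$ may exceed $4\pi(m+1)$ by an amount of order $1/m$. We need a barrier around $\Ph_m$ that is higher than this.

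\begin{prop}\label{barrier}
There is $\eta\in(0,1)$ such that, for all large $m$, every $\delta$-sequence of order $m$ with $W_\infty\leq4\pi(m+1)+\eta$ satisfies $\DD_\infty<\delta$.
\end{prop}

\begin{proof}
If not, there are $m_j\to\infty$ and, for each $j$, a $\delta$-sequence of order $m_j$ with $\DD_\infty=\delta$ and $W_\infty\leq4\pi(m_j+1)+1/j$. Denote by $v_j$, $\mu_j^\pm$, $W_j$ the limits $\n_\infty$, $\mu_\infty^\pm$, $W_\infty$ of the $j$-th sequence. By Proposition \ref{gap},
\begin{equation}\label{almosthol}
\mu^-(\widetilde v_j)(S^2)\leq\frac1j,\qquad \frac{W_j}{m_j}\to4\pi .
\end{equation}
We shall prove that $\DD_\infty\to0$ along a subsequence, which is a contradiction.

\textbf{Step 1. The limit near the equator.} We work in the $u$-plane. The measures $\mu_j^\pm$ are $2\pi$-periodic and invariant under $u\mapsto-u$, with mass at most $W_j/m_j$ per period. The vector $v_j(u+2\pi)$ is obtained from $v_j(u)$ by a rotation of angle $2\pi/m_j$. Along a subsequence,
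\[
v_j\rightharpoonup N\ \text{ in }W^{1,2}_{\mathrm{loc}}(\C),\qquad \mu_j^\pm\rightharpoonup M^\pm .
\]
The measures $M^\pm$ have the same symmetries, and mass at most $4\pi$ per period. The map $N$ is $2\pi$-periodic with finite energy per period. So it defines a $W^{1,2}$ map on the $\zeta$-sphere, which commutes with $\sigma$. The folded maps $\widetilde v_j$ converge weakly to $\widetilde N$, and \eqref{almosthol} gives $\mu^-(\widetilde N)=0$. By Lemma \ref{fold}(3), there are three cases: $N$ is constant, or $N=\widetilde N$ is a non-constant Blaschke product, or $N=\sigma\circ\widetilde N$ with $\widetilde N$ such a product.

Let $\vec\Psi_j$ be a sufficiently late term of the $j$-th sequence. We can arrange that, in the $u$-plane, the Gauss maps of $\vec\Psi_j$ converge weakly to $N$ and their measures $\mu^\pm$ converge to $M^\pm$. By Lemma \ref{factor}, we can also arrange that the gradients of their conformal factors are bounded in $L^{3/2}(\{|u-\pi|<1\})$. Theorem \ref{concentration} gives
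\[
M^\pm=\mu^\pm(N)+4\pi\sum_pd_p^\pm\,\delta_p+\varrho .
\]
Let $\chi_0,\chi_\pi$ be the cut-off functions centred at $u=0,\pi$. By Lemma \ref{bubble} and \eqref{small},
\[
\int\chi_0\,d(M^+-M^-)>0,\qquad\int\chi_\pi\,d(M^--M^+)>0 .
\]
If $\mu^+(N)=0$, the first inequality forces $d_p\geq1$ for some $p$ with $|p|<1$. This atom carries all the mass of $M^+$ in a period, so $p=0$ by symmetry. The same reasoning applies to $M^-$. Thus, on one period,
\begin{equation}\label{atoms}
\mu^+(N)=0\ \Longrightarrow\ M^+=4\pi\delta_0,\qquad\qquad
\mu^-(N)=0\ \Longrightarrow\ M^-=4\pi\delta_\pi .
\end{equation}

In the second of the three cases, $\mu^+(N)$ already has mass at least $4\pi$ per period, so $M^+=\mu^+(N)=J(N)$. By \eqref{atoms}, $M^+-M^-=J(N)-4\pi\delta_\pi$ near $\pi$. Lemma \ref{codazzi}, applied to $\vec\Psi_j$, gives $dN(\pi)=0$, which contradicts Lemma \ref{fold}(3). The second case is excluded.

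\textbf{Step 2. The limit on the northern hemisphere.} On the unit disc $D^2=\{|z|<1\}$ consider $w_j=z\circ\widetilde v_j$, so that $|w_j|\leq1$. The density of $\mu^-(\widetilde v_j)$ is
\[
\frac{4|\partial_{\bar z}w_j|^2}{(1+|w_j|^2)^2}\geq|\partial_{\bar z}w_j|^2 .
\]
Write $w_j=b_j+f_j$, where $b_j$ is harmonic and $f_j\in W^{1,2}_0(D^2)$. Then $\partial_{\bar z}b_j$ and $\partial_{\bar z}f_j$ are orthogonal in $L^2$, so
\begin{equation}\label{fsmall}
\int_{D^2}|\nabla f_j|^2=4\int_{D^2}|\partial_{\bar z}f_j|^2\leq\frac4j .
\end{equation}
We have $|b_j|\leq1$, and by symmetry $b_j$ contains only Fourier modes congruent to $1$ modulo $m_j$. Therefore
\begin{equation}\label{fourier}
|b_j(z)-c_jz|\leq4|z|^{m_j-1}\quad\text{if }|z|^{m_j}\leq\tfrac12,\qquad
c_j=\frac1{2\pi}\int_0^{2\pi}w_j(e^{iu/m_j})\,e^{-iu/m_j}\,du .
\end{equation}
The numbers $c_j$ are real, because $w_j(\bar z)=\overline{w_j(z)}$. By Step 1 and the convergence of traces, $c_j$ tends to the mean $c$ of $z\circ\widetilde N$ over $\{|\zeta|=1\}$. As $z\circ\widetilde N$ is holomorphic, $c$ is its value at $\zeta=0$. So $c=\pm1$ if $N$ is constant, and $|c|<1$ otherwise.

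By \eqref{fsmall} and \eqref{fourier}, $w_j\to cz$ in $W^{1,2}_{\mathrm{loc}}(D^2)$. Since $|\nabla v_j|\leq2|\nabla w_j|$, a subsequence of $v_j$ converges weakly in $W^{1,2}_{\mathrm{loc}}(D^2)$, and strongly in $L^2(D^2)$, to a map $v$ with $z\circ\widetilde v=cz$. The function $|v_3|$ is smooth and positive on $D^2$, so $v_3$ has constant sign there. As in Step 2 of Proposition \ref{gap}, the bound $\int|v_j-x|^2d\vol\leq\delta$ forces
\begin{equation}\label{main}
v_3>0\quad\text{and}\quad z\circ v=cz\qquad\text{on }D^2 .
\end{equation}

\textbf{Step 3. Matching the two limits.} We now exclude the third case. In that case $|c|<1$, and $N_3<0$ on $\{\Im u>0\}$. Put $\kappa=(1-|c|)/4$, choose $L$ with $4e^{-L}<\kappa$, and let $U_j=\{|z|\leq e^{-L/m_j}\}$. By \eqref{fourier}, $|b_j|\leq1-2\kappa$ on $U_j$ for large $j$. Define
\[
\Theta(y)=\max\{-1,\min\{1,y_3/\kappa\}\},\qquad y\in S^2 .
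\]
The gradient of $\Theta(v_j)$ vanishes almost everywhere outside the set $\{|v_{j,3}|<\kappa\}$. On this set $|w_j|\geq1-\kappa$, so $|f_j|\geq\kappa$ on its intersection with $U_j$. Since $|b_j|\leq1$, the function $(1-|z|)|\nabla b_j|$ is bounded by a universal constant. By Hardy's inequality and \eqref{fsmall},
\[
\int_{U_j}|\nabla\Theta(v_j)|^2\leq C_\kappa\int_{D^2}\left(|\nabla f_j|^2+\frac{|f_j|^2}{(1-|z|)^2}\right)\leq C'_\kappa\int_{D^2}|\nabla f_j|^2\longrightarrow0 .
\]
Hence the means of $\Theta(v_j)$ over the circles $|z|=1/2$ and $|z|=e^{-L/m_j}$ differ by $o(1)$. The first tends to the mean of $\Theta(v)$ over $|z|=1/2$, which is positive by \eqref{main}. The second tends to the mean of $\Theta(N)$ over a period of the line $\Im u=L$, which is negative. This is a contradiction.

\textbf{Step 4. Conclusion.} Thus $N$ is constant and $c=\pm1$. If $c=-1$, then $v(x)=(-x_1,-x_2,x_3)$, which is incompatible with $\int|v_j-x|^2d\vol\leq\delta$. So $c=1$ and $\int_{S^2}|v_j-x|^2d\vol\to0$. By \eqref{almosthol} and \eqref{atoms},
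\begin{align*}
\frac1{m_j}\int(1-\chi_A)\,d\mu_j^+&=\frac{W_j}{m_j}-\int\chi_0\,d\mu_j^+\longrightarrow0,\\
\frac1{m_j}\int(1-\chi_B)\,d\mu_j^-&=\frac{W_j-4\pi}{m_j}-\int\chi_\pi\,d\mu_j^-\longrightarrow0 .
\end{align*}
All three terms of $\DD_\infty$ tend to $0$, as claimed.
\end{proof}

\section{The topology of the sublevel sets}\label{s6}

\subsection{Finitely many symmetry conditions suffice}

Let $C$ and $\eta$ be given by Propositions \ref{model} and \ref{barrier}. Fix $m_0\geq C/\eta$ so large that Propositions \ref{model}, \ref{gap} and \ref{barrier} apply for $m\geq m_0$, and that $\DD(\Ph_m)<\delta$ and $\TT(\Ph_m)>1$.

\begin{prop}\label{trap}
For every $m\geq m_0$ there are a number $a_m>4\pi(m+1)$, a finite-dimensional real representation $V$ of $G$ with $V^G=\{0\}$, and a continuous equivariant map $F:\Conf\to V$ with the following property. If $\Ph\in\Conf$ satisfies
\[
F(\Ph)=0,\qquad\DD(\Ph)\leq\delta,\qquad\TT(\Ph)\geq1,\qquad W(\Ph)\leq4\pi(m+1)+\eta,
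\]
then $\DD(\Ph)<\delta$, $\TT(\Ph)>1$ and $W(\Ph)>a_m$.
\end{prop}

\begin{proof}
Let $L_1,L_2,\dots$ be the observables associated with a countable dense set of functions $\varphi$. Let $V_0$ be the space of real functions on $G$ with zero sum, with the action $(h\cdot f)(g)=f(h^{-1}g)$. It has no non-zero fixed vector. Define $F_k:\Conf\to V_0^{\,k}$ by
\[
F_k(\Ph)=\left(g\mapsto L_i(g^{-1}\cdot\Ph)-\frac1{|G|}\sum_{h\in G}L_i(h\cdot\Ph)\right)_{1\leq i\leq k}.
\]
This map is continuous and equivariant. We claim that $F=F_k$ and $a_m=4\pi(m+1)+1/k$ have the required property for some $k$.

Otherwise, choose a counterexample $\Ph_k$ for each $k$. The energies are bounded, so by density the equations $F_k(\Ph_k)=0$ imply condition (b) of Definition \ref{defseq}. A subsequence is then a $\delta$-sequence with $W_\infty\leq4\pi(m+1)+\eta$, for which $\DD_\infty=\delta$, or $\TT_\infty=1$, or $W_\infty\leq4\pi(m+1)$. This contradicts Proposition \ref{barrier} or Proposition \ref{gap}.
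\end{proof}

Since $V^G=\{0\}$, the map $F$ vanishes on symmetric immersions. In particular
\begin{equation}\label{am}
4\pi(m+1)<a_m<W(\Ph_m)<4\pi(m+1)+\frac Cm .
\end{equation}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
Let $m\geq m_0$ be a power of two, so that $G$ is a $2$-group. Write $a=a_m$ and let $b$ be as in the statement. The map $\Ph\mapsto\Ph\circ h_{\Ph}$ is a retraction of $\Imm$ onto $\Conf$ that preserves $W$. It therefore suffices to prove that $H_*(\Conf^b,\Conf^a;\Z/2)\neq0$.

On $\Conf^b$ consider the continuous invariant function
\[
\theta=\min\{\delta-\DD,\ \TT-1,\ W-a\}.
\]
By Proposition \ref{trap}, $F$ does not vanish on $\{\theta=0\}$. So the map
\[
P:\Conf^b\to S^V=V\cup\{\infty\},\qquad
P=\begin{cases}F/\theta&\text{where }\theta>0,\\ \infty&\text{where }\theta\leq0,\end{cases}
\]
is continuous and equivariant. It sends $\Conf^a$ to $\infty$. By \eqref{am}, the fixed point $\Ph_m$ belongs to $\Conf^b$, and $P(\Ph_m)=0$.

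For a $G$-space $X$ put $\Pi(X)=\pi_0\big((X^\wedge_2)^{hG}\big)$, with the notation of Theorem \ref{sullivan}. This is a functor of $X$, and each fixed point of $X$ defines an element of $\Pi(X)$. The fixed points of $S^V$ are $0$ and $\infty$. By Theorem \ref{sullivan}(2), they define distinct elements of $\Pi(S^V)$. Now $\Pi(P)$ sends the class of $\Ph_m$ to that of $0$, and it sends the image of $\Pi(\Conf^a)$ to the class of $\infty$. Hence $\Pi(\Conf^a)\to\Pi(\Conf^b)$ is not surjective. By Theorem \ref{sullivan}(1), the inclusion $\Conf^a\subset\Conf^b$ does not induce an isomorphism in homology modulo $2$, as required.

Finally, take $b=4\pi(m+1)+C/m$. If every level in $[a,b]$ were regular, then by compactness the inclusion $\Imm^a\subset\Imm^b$ would be a finite composition of weak homotopy equivalences. So $[a,b]$ contains a critical level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
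By Theorem \ref{A}, the inclusion $\Imm^{a_m}\subset\Imm^b$ is not a weak homotopy equivalence. So there is a map $\gamma_0:(B^d,\partial B^d)\to(\Imm^b,\Imm^{a_m})$ that is not homotopic in $\Imm^b$, relative to $\partial B^d$, to a map with values in $\Imm^{a_m}$. Then
\[
\sup_{\partial B^d}W\circ\gamma_0<a_m\leq\beta<b ,
\]
and the interval $[a_m,b)$ contains no multiple of $4\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\mathscr V_m$ be the path component of $\Ph_m$, and consider a path in $\mathscr V_m$ that starts at $\Ph_m$. By Lemma \ref{equivunif} and Theorem \ref{unif}, we may reparametrise it into a path of symmetric conformal immersions with the same starting point and the same energies. The map $F$ vanishes along this path. By Proposition \ref{trap}, the set of times at which $\DD\leq\delta$ and $\TT\geq1$ is both open and closed. So these inequalities always hold, and $W>a_m$ along the path. With \eqref{am}, this gives the bounds on the infimum.

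The Willmore flow decreases $W$, and it preserves the symmetry because its solutions are unique. So it stays in $\mathscr V_m$, and its energy decreases to a limit in $[a_m,4\pi(m+1)+\eta)$.
\end{proof}

\section{Appendix}

\subsection{Maps to the two-sphere and elliptic estimates}

For an integer $d$ we write $d^\pm=\max\{\pm d,0\}$.

\begin{theorem}[\cite{BCL}, \cite{GMS}]\label{concentration}
Let $U$ be a Riemann surface. Assume that $v_k\in C^\infty(U,S^2)$ converges weakly in $W^{1,2}_{\mathrm{loc}}$ to $v$, and that $\mu^\pm(v_k)\rightharpoonup\mu^\pm$. Then there is a locally finite family of integers $d_p$ such that
\[
\mu^+-\mu^-=J(v)+4\pi\sum_pd_p\,\delta_p .
\]
Consequently $\mu^\pm=\mu^\pm(v)+4\pi\sum_pd_p^\pm\,\delta_p+\varrho$, with the same non-negative measure $\varrho$ for both signs.
\end{theorem}

The consequence is obtained as follows. The measure $\mu^++\mu^-$ dominates $\frac12|\nabla v|^2$ by lower semicontinuity, and it dominates $4\pi\sum|d_p|\delta_p$. These two measures are mutually singular, so it dominates their sum. The difference is $2\varrho$.

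\begin{theorem}[\cite{BN}]\label{degree}
Every $v\in W^{1,2}(S^2,S^2)$ has an integer degree, and $\int f(v)J(v)=\deg v\int_{S^2}f\,d\vol$ for every continuous $f$. If $w\in W^{1,2}(D^2,\C)$ has a trace $\gamma$ of modulus one, then $\int_{D^2}d(\Re w)\wedge d(\Im w)=\pi\deg\gamma$. Here $\deg\gamma$ is the winding number of any sufficiently fine mollification of $\gamma$.
\end{theorem}

\begin{theorem}[\cite{BMS}, \cite{topping}]\label{stability}
There is a constant $C_1$ such that for every $v\in W^{1,2}(S^2,S^2)$ of degree one, there is a holomorphic bijection $\omega$ of $S^2$ with $\int|\nabla(v-\omega)|^2\leq C_1\,\mu^-(v)(S^2)$.
\end{theorem}

\begin{theorem}[\cite{BM}]\label{BM}
If $f$ vanishes on the boundary of a disc $U\subset\C$ and $\|\Delta f\|_{L^1(U)}\leq1$, then $\int_Ue^{6|f|}$ is bounded by a constant depending only on $U$.
\end{theorem}

\begin{theorem}[\cite{EE}, \cite{ahlfors}]\label{unif}
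For every $\Ph\in\Imm$ there is a unique orientation-preserving diffeomorphism $h_{\Ph}$ of $S^2$, fixing $e_1$ and the two poles, such that $\Ph\circ h_{\Ph}$ is conformal. It depends continuously on $\Ph$. Moreover, a sequence of quasiconformal homeomorphisms of $S^2$ that fix three given points, and whose dilatations tend to $1$, converges uniformly to the identity.
\end{theorem}

\subsection{Homotopy fixed points}

Let $X\mapsto X_2^\wedge$ be the Bousfield--Kan completion functor with coefficients in $\Z/2$. If $G$ is a finite group and $Y$ is a $G$-space, let $Y^{hG}$ be the space of equivariant maps from a contractible free $G$-complex $EG$ to $Y$.

\begin{theorem}\label{sullivan}
Let $G$ be a finite $2$-group.
\begin{enumerate}
\item[(1)] \emph{(\cite{BK})} If an equivariant map $X\to Y$ induces an isomorphism on $H_*(\,\cdot\,;\Z/2)$, then $X_2^\wedge\to Y_2^\wedge$ is a weak homotopy equivalence. Hence so is $(X_2^\wedge)^{hG}\to(Y_2^\wedge)^{hG}$.
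\item[(2)] \emph{(Generalised Sullivan conjecture; \cite{carlsson}, \cite{lannes})} If $X$ is a finite $G$-complex, the natural map $(X^G)^\wedge_2\to(X^\wedge_2)^{hG}$ is a weak homotopy equivalence. In particular, distinct components of $X^G$ are sent to distinct components of $(X^\wedge_2)^{hG}$.
\end{enumerate}
\end{theorem}

\end{document}
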